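\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Resonance rigidity of plane obstacles]{Resonance rigidity of plane obstacles with one symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected plane obstacle with an axis of symmetry is resonance rigid among such obstacles: a continuous deformation which preserves the Dirichlet resonances consists of congruent obstacles. The obstacle need not be convex, smooth, generic or close to a disc. We also prove that smoothness and real analyticity of the boundary are resonance invariants, and we exhibit an infinite dimensional family of analytic obstacles which are determined by their resonances among all connected obstacles. The proofs rest on an explicit formula for the small resonances on distant sheets of the logarithmic plane in terms of the exterior conformal map.
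\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the inverse resonance problem for a connected obstacle $K \subset \R^2$ with Dirichlet boundary conditions. Its main purpose is to settle, for obstacles with one mirror symmetry, the exterior form of the spectral rigidity problem: can one deform $K$ without moving its resonances?

For the eigenvalues of a smooth bounded domain, it is conjectured that no non-trivial deformation exists (cf. Sarnak \cite{S}). The conjecture is open even for convex domains with a mirror symmetry. Colin de Verdi\`ere \cite{CV} treated generic analytic domains with two symmetries, and Zelditch \cite{Z2} generic analytic domains with one. Without analyticity, De Simoi--Kaloshin--Wei \cite{DKW} proved rigidity among axially symmetric domains close to a disc.

Less is known about resonances (see \cite{DH}). The ball is determined by its Dirichlet resonances in $\R^3$ \cite{HZw}, and by its Neumann resonances in odd dimensions \cite{C1}. In the plane, Hassell--Zelditch \cite{HZe} proved that a set of smooth obstacles with the same scattering phase is compact. Zelditch \cite{Z3} recovered an analytic obstacle made of two components which are mirror images of each other. That proof uses the wave invariants of the ray trapped between the components. A connected obstacle may have no trapped rays, and the invariants of a ray depend only on the Taylor series of the boundary at its reflection points.

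We work instead with resonances of small modulus, and the role of the Taylor series is taken by the Laurent series of the exterior conformal map. That series converges, and determines the obstacle, however rough the boundary may be. We obtain the following:

\begin{itemize}
\item Every obstacle with an axis of symmetry is resonance rigid among such obstacles.

\item One can hear whether the boundary of an obstacle is $C^{\infty}$, and whether it is real analytic. The problem of hearing analyticity was posed by Zelditch \cite[Problem 4.4]{Z4}. For the interior spectrum it was recently solved by Zhou \cite{Zh} among smooth strictly convex domains. For resonances we need neither convexity nor a priori regularity.

\item An analytic obstacle whose Laurent coefficients are non-negative is determined by its resonances among all connected obstacles.

\item A symmetric bump on a flat wall is determined by its resonances among symmetric bumps.
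\end{itemize}

We first describe the invariants informally. The precise statements are in \S \ref{MAIN}.

\subsection{Resonances on distant sheets}

By an {\it obstacle} we mean the closure $K$ of a non-empty bounded connected open set in $\R^2 = \C$, such that $\Omega = \R^2 \setminus K$ is connected. Nothing is assumed about $\partial K$. We denote by
\begin{equation} \label{PSI}
\psi(\zeta) = c \Big( \zeta + b_0 + \sum_{k = 1}^{\infty} b_k \zeta^{-k} \Big), \qquad c > 0,
\end{equation}
the conformal map of $\{|\zeta| > 1\}$ onto $\Omega$. Thus $c$ is the logarithmic capacity of $K$.

Let $\Delta_{\Omega} \leq 0$ be the Dirichlet Laplacian. The resolvent $R_{\Omega}(\lambda) = (-\Delta_{\Omega} - \lambda^2)^{-1}$, as an operator $L^2_{comp} \to L^2_{loc}$, continues meromorphically from $\{0 < \arg \lambda < \pi\}$ to the logarithmic cover $\Lambda$ of $\C \setminus \{0\}$. We write $\Res(K) \subset \Lambda$ for its set of poles, and call two obstacles {\it isopolar} if these sets coincide. Multiplicities will not be needed.

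In a sector where $\arg \lambda$ is bounded there are no resonances near $0$ (cf. \cite{CD}). When $|\arg \lambda|$ is large, however, $\lambda^{2n} \log \lambda$ can be of size one although $|\lambda|$ is small. We will see that for each $n \geq 1$ there are sequences of resonances in this regime. For the unit disc they are zeros of the Hankel function $H^{(1)}_n$.

\subsection{Reduction to finite matrices}

The resonances are the points at which the single layer operator of $K$ fails to be invertible. This operator has the form $A(\mu) + w J(\mu)$, where $\mu = -\lambda^2/4$ and $w$ is an affine function of $\log \lambda$. The $m$th angular mode enters $J(\mu)$ with the factor $\mu^{|m|}$. Hence, if $\mu \to 0$ with $\mu^n w$ fixed, the modes $|m| > n$ disappear and the modes $|m| < n$ turn into linear constraints. What remains is a $2 \times 2$ eigenvalue problem for the modes $\pm n$.

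Its eigenvalues have the form $n c^{2n}(p_n \pm |q_n|)$, where $p_n$ and $q_n$ are explicit rational functions of finitely many $b_k, \bar{b}_k$ (see (\ref{PQ})). For instance,
$$p_1 = 1, \quad q_1 = b_1, \quad p_2 = 1 - \frac{2 |b_2|^2}{1 - |b_1|^2}, \quad q_2 = 2 b_3 + b_1^2 + \frac{2 \bar{b}_1 b_2^2}{1 - |b_1|^2}.$$
The last coefficient to occur in $p_n$ is $b_{2n-2}$, and the last in $q_n$ is $b_{2n-1}$. Once its predecessors are known, each $b_k$ is confined to a circle. For a symmetric obstacle $b_k$ is real, which leaves at most two values.

\subsection{The dependence on $n$}

The remaining information comes from letting $n \to \infty$. The sequences $1 - p_n$ and $|q_n|$ behave much like the gap lengths of a Hill operator, which determine an even potential up to a sequence of signs \cite{GT}, and whose decay detects analyticity \cite{Tr}. We also calculate the first correction in $\mu$ to the $2 \times 2$ problem. Its asymptotic expansion in $n$ yields all of the moments $\sum_k k^{2m+1} |b_k|^2$.

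Several ingredients come from earlier work. The scheme of reducing the resolvent to a layer operator, and then computing each invariant modulo lower coefficients of the boundary, is the one used for wave invariants in \cite{Z1, Z2}. The affine dependence on the sheet number is exploited by Christiansen--Hislop \cite{CH} and Christiansen \cite{C2}. For layer operators on arbitrary compact sets we refer to \cite{CS}. The matrix which appears at $\mu = 0$ consists of the generalized polarization tensors of a perfect conductor. Kang--Lee--Lim \cite{KLL} and Choi--Kim--Lim \cite{CKL} related these tensors to $\psi$ and its Grunsky coefficients, and recovered $\psi$ from them. In our problem the entries of the matrix are not given, but only the eigenvalues of its successive Schur complements.

\subsection{\label{MAIN} Main results}

The formula on which everything depends is the following.

\begin{theo} \label{FORMULA}
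Let $K$ be an obstacle and let $n \geq 1$. The finite non-zero limit points of $\lambda^{2n} \log \lambda$, as $|\lambda| \to 0$ in $\Res(K)$, are exactly the numbers
\begin{equation} \label{LIMITS}
\frac{2^{2n-1}\, n!\, (n-1)!}{c^{2n} \, (p_n \pm |q_n|)}.
\end{equation}
The capacity $c$ and all of the numbers $p_n, |q_n|$ are determined by $\Res(K)$.
\end{theo}

Our principal application is to rigidity.

\begin{theo} \label{RIGID}
Let $K_t$, $0 \leq t \leq 1$, be a family of obstacles which is continuous in the Hausdorff metric, and suppose that each $K_t$ has an axis of symmetry. If $\Res(K_t)$ is independent of $t$, then each $K_t$ is the image of $K_0$ under a rigid motion.
\end{theo}

The next two results make no symmetry assumption on the competing obstacle $\tilde{K}$. We mark with a tilde the quantities attached to it.

\begin{theo} \label{REG}
Let $K, \tilde{K}$ be isopolar obstacles. If $\partial K$ is a $C^{\infty}$ (resp. real analytic) Jordan curve, then so is $\partial \tilde{K}$.
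\end{theo}

\begin{theo} \label{ANALYTIC}
Let $K$ be bounded by a real analytic Jordan curve, and let $\tilde{K}$ be any obstacle isopolar to it. Then:

\noindent (i) $|\tilde{b}_k| = |b_k|$ for all $k \geq 1$. In particular, $K$ and $\tilde{K}$ have rotational symmetries of the same orders.

\noindent (ii) If $b_k \geq 0$ for all $k \geq 1$, then $\tilde{K}$ is congruent to $K$.
\end{theo}

Part (ii) applies, for example, to every exponentially decreasing sequence $b_k \geq 0$ with $\sum k b_k < 1$. Finally, when $K$ is symmetric in both coordinate axes, the domain $\Omega^+ = \Omega \cap \{\im z > 0\}$ is a half plane with a symmetric bump removed.

\begin{theo} \label{BUMP}
Let $K, \tilde{K}$ be obstacles which are symmetric in both coordinate axes. If the Dirichlet Laplacians of $\Omega^+$ and $\tilde{\Omega}^+$ have the same resonances, then $K = \tilde{K}$.
\end{theo}

The proofs use only the resonances with $|\lambda| < \epsilon$, for any fixed $\epsilon > 0$, but they use infinitely many sheets of $\Lambda$. We do not know whether two non-congruent symmetric obstacles can be isopolar, nor whether the symmetry can be dropped from Theorem \ref{RIGID}.

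\tableofcontents

\section{\label{CONF} Conformal maps and the Grunsky matrix}

In this section we fix notation, recall some facts on univalent functions from \cite{P1, P2}, and define the numbers $p_n, q_n$.

A translation of $K$ changes only the coefficient $b_0$ in (\ref{PSI}). A rotation through the angle $\phi$ acts by
\begin{equation} \label{ROT}
b_k \mapsto e^{i(k+1)\phi} b_k.
\end{equation}
The obstacle is symmetric in the real axis if and only if all $b_k$ are real.

We will use two standard facts about a compact connected set $E$ with more than one point. First, by the Carath\'eodory kernel theorem, the coefficients $c, b_k$ of the map onto the unbounded component of $\C \setminus E$ depend continuously on $E$ in the Hausdorff metric. Second, a monic polynomial of degree $m$ has supremum at least $c(E)^m$ on $E$.

\subsection{Grunsky coefficients}

The Grunsky coefficients $g_{jl} = g_{lj}$ are defined by
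\begin{equation} \label{GRUNSKY}
\psi(\zeta) - \psi(\eta) = c\, (\zeta - \eta) \exp \Big( - \sum_{j, l \geq 1} g_{jl} \zeta^{-j} \eta^{-l} \Big).
\end{equation}
The Faber polynomials $F_j(z) = (z/c)^j - j b_0 (z/c)^{j-1} + \cdots$ satisfy
\begin{equation} \label{FABER}
F_j(\psi(\zeta)) = \zeta^j + j \sum_{l \geq 1} g_{jl} \zeta^{-l}.
\end{equation}
The Grunsky matrix $G$ has the entries $G_{jl} = \sqrt{jl}\, g_{jl}$, and we write $G^{(n)}$ for its upper left $n \times n$ corner. From (\ref{PSI}) we have
\begin{equation} \label{QUOT}
\frac{\psi(\zeta) - \psi(\eta)}{c (\zeta - \eta)} = 1 - \sum_{j, l \geq 1} b_{j + l - 1} \zeta^{-j} \eta^{-l},
\end{equation}
and on taking logarithms we get
\begin{equation} \label{GPOLY}
g_{jl} = \sum_{r \geq 1} \frac{1}{r} \sum_{\substack{j_1 + \cdots + j_r = j \\ l_1 + \cdots + l_r = l}} b_{j_1 + l_1 - 1} \cdots b_{j_r + l_r - 1} \qquad (j_i, l_i \geq 1).
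\end{equation}
Thus $g_{jl} - b_{j+l-1}$ is a polynomial in $b_1, \dots, b_{j+l-3}$ with non-negative coefficients, and $g_{k1} = b_k$.

\begin{lem} \label{DECAY}
The boundary $\partial K$ is a $C^{\infty}$ (resp. real analytic) Jordan curve if and only if $g_{jl}$ is rapidly (resp. exponentially) decreasing in $j + l$. In that case $\|G\| < 1$ on $\ell^2$.
\end{lem}

\begin{proof}
Suppose that $\partial K$ is such a curve. By the Kellogg--Warschawski theorem (resp. by reflection), $\psi$ extends smoothly (resp. analytically) and injectively to $\{|\zeta| \geq 1\}$, with $\psi' \neq 0$. So the $b_k$ decrease rapidly (resp. exponentially). Hence (\ref{QUOT}) is a nowhere vanishing smooth (resp. holomorphic) function of $(\zeta^{-1}, \eta^{-1})$ on the closed bidisc. Its logarithm has the same regularity, which gives the decay of $g_{jl}$.

Conversely, if $g_{jl}$ decays in this way, then so does $b_k = g_{k1}$. Therefore $\psi$ extends smoothly (resp. analytically) to the unit circle, and (\ref{GRUNSKY}) remains true there. Since the exponential does not vanish, $\psi$ is injective on the circle and $\psi' \neq 0$. The image of the circle is $\partial \Omega = \partial K$.

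The inequality $\|G\| < 1$ holds whenever $\partial K$ is a quasicircle \cite[\S 9.4]{P1}.
\end{proof}

\subsection{The numbers $p_n$ and $q_n$}

If $P$ is a polynomial and $P(\psi(\zeta)) = \sum_m \alpha_m \zeta^m$, then Green's formula on the level curves of $|\psi^{-1}|$ gives the area formula
\begin{equation} \label{AREA}
\frac{1}{\pi} \int_K |P'|^2 dx = \sum_m m |\alpha_m|^2.
\end{equation}
For $a \in \C^n$ we put
$$E_n(a) = |a|^2 + \re \, (a^T G^{(n)} a), \qquad P_a = \sum_{j = 1}^n a_j \frac{F_j}{\sqrt{j}}.$$
By (\ref{FABER}) and (\ref{AREA}),
\begin{equation} \label{LOWER}
2 E_n(a) \; \geq \; |a|^2 - |G^{(n)} a|^2 \; \geq \; \frac{1}{\pi} \int_K |P_a'|^2 dx.
\end{equation}
Since $K$ has interior points, it follows that $\|G^{(n)}\| < 1$ and that $E_n$ is positive definite.

Now write $\Gamma = G^{(n-1)}$, let $v = (G_{jn})_{j < n} \in \C^{n-1}$, and put $B = (I - \bar{\Gamma} \Gamma)^{-1}$. As $\Gamma$ is symmetric, $B$ is Hermitian and $B \geq I$. We define
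\begin{equation} \label{PQ}
p_n = 1 - v^T B \bar{v}, \qquad q_n = G_{nn} + v^T B \bar{\Gamma} v,
\end{equation}
where the terms involving $v$ are absent if $n = 1$.

\begin{prop} \label{PQPROP}
For every obstacle:

\noindent (i) The minimum of $E_n(a)$ over $a_1, \dots, a_{n-1}$ equals $p_n |a_n|^2 + \re (q_n a_n^2)$.

\noindent (ii) $\sum_{j < n} |G_{jn}|^2 \leq 1 - p_n$ and $|q_n - G_{nn}| \leq 1 - p_n$.

\noindent (iii) $p_n > |q_n|$, and $(p_n \pm |q_n|)^{1/n} \to 1$ as $n \to \infty$.
\end{prop}

\begin{proof}
(i) With $a = (x, a_n)$ we have
$$E_n(a) = |x|^2 + \re (x^T \Gamma x) + 2 \re (a_n v^T x) + |a_n|^2 + \re (G_{nn} a_n^2).$$
The critical point satisfies $\bar{x} + \Gamma x + a_n v = 0$. Combining this equation with its conjugate gives $x = B (a_n \bar{\Gamma} v - \bar{a}_n \bar{v})$. At this point the first three terms add up to $\re (a_n v^T x)$, and (i) follows.

(ii) The first inequality holds because $B \geq I$. For the second, we compare the minimum in (i) with the value at $x = 0$. This gives $\re ((q_n - G_{nn}) a_n^2) \leq (1 - p_n) |a_n|^2$ for all $a_n$.

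(iii) By (i), $p_n - |q_n|$ is the minimum of $E_n$ on $\{|a_n| = 1\}$. It is therefore positive, and $p_n + |q_n| \leq 2$. Let $E$ be a compact connected subset of the interior of $K$ with more than one point, and let $\delta$ be its distance from $\partial K$. If $|a_n| = 1$, the leading coefficient of $P_a'$ has modulus $\sqrt{n}\, c^{-n}$. By (\ref{LOWER}) and the mean value inequality,
$$2 E_n(a) \geq \delta^2 \sup_E |P_a'|^2 \geq \delta^2 n \, c^{-2n} c(E)^{2n - 2}.$$
Since $K$ is the closure of a connected open set, we may take $E$ arbitrarily close to $K$ in the Hausdorff metric. Then $c(E)$ is arbitrarily close to $c$.
\end{proof}

The next Proposition isolates the last Laurent coefficient in each of these numbers.

\begin{prop} \label{TOP}
There are functions $z_k = z_k(b_1, \dots, b_{k-1})$, and functions $\alpha_n > 0$, $\beta_n$ of $b_1, \dots, b_{2n-3}$, which are the same for all obstacles, such that
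$$q_n = n (b_{2n-1} - z_{2n-1}) \quad (n \geq 1), \qquad p_n = \beta_n - \alpha_n |b_{2n-2} - z_{2n-2}|^2 \quad (n \geq 2).$$
\end{prop}

\begin{proof}
By (\ref{GPOLY}), the matrices $\Gamma, B$ and the components $v_1, \dots, v_{n-2}$ depend only on $b_1, \dots, b_{2n-3}$. So do the differences
$$v_{n-1} - \sqrt{n(n-1)}\, b_{2n-2}, \qquad G_{nn} - n\, b_{2n-1}.$$
This gives the formula for $q_n$. It also shows that $v^T B \bar{v}$ is a Hermitian quadratic polynomial in $b_{2n-2}$ with leading coefficient $\alpha_n = n(n-1) B_{n-1, n-1} > 0$. The formula for $p_n$ follows by completing the square.
\end{proof}

\section{\label{LAYER} The resolvent and the single layer operator}

The purpose of this section is to identify the small resonances with the zeros of a determinant in two variables.

\subsection{The layer operator}

We fix $L$ so large that all obstacles under discussion lie in $\{|x| < L/2\}$. With $\gamma$ denoting Euler's constant, we put
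\begin{equation} \label{MUW}
\mu = - \frac{\lambda^2}{4}, \qquad w = - 2 \log \frac{L \lambda}{2} + i \pi - 2 \gamma.
\end{equation}
Then $w \in \C$ is a global coordinate on $\Lambda$, and $\mu = \kappa e^{-w}$ with $\kappa = (L e^{\gamma})^{-2}$. The free resolvent $R_0(\lambda)$ has the kernel $\frac{i}{4} H^{(1)}_0(\lambda r)$, where $r = |x - y|$. The series for the Hankel function \cite{W} reads
\begin{equation} \label{HANKEL}
4 \pi \cdot \frac{i}{4} H_0^{(1)}(\lambda r) = \sum_{k = 0}^{\infty} \frac{(\mu r^2)^k}{(k!)^2} \Big( w - 2 \log \frac{r}{L} + 2 \sum_{j = 1}^k \frac{1}{j} \Big).
\end{equation}

Since $\partial K$ may be irregular, we take as our space of densities
$$X = \{ f \in H^{-1}(\R^2) : \operatorname{supp} f \subset K \}.$$
The brackets $\la \cdot, \cdot \ra$ denote bilinear pairings. A function $u \in H^1_{loc}(\R^2)$ defines an element $[u]$ of the dual space $X'$. As $X$ is the annihilator of $C_0^{\infty}(\Omega)$, we have $[u] = 0$ if and only if $\chi u \in H^1_0(\Omega)$ for all $\chi \in C_0^{\infty}(\R^2)$. Here $H^1_0(\Omega)$ is regarded as a subspace of $H^1(\R^2)$. The single layer operator is
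$$Q(\lambda) : X \to X', \qquad Q(\lambda) f = 4 \pi [R_0(\lambda) f].$$
It is symmetric with respect to the bilinear pairing. By (\ref{HANKEL}),
\begin{equation} \label{PENCIL}
Q(\lambda) = A(\mu) + w J(\mu),
\end{equation}
where $J(\mu)$ has the kernel $\sum_k (\mu r^2)^k / (k!)^2$ and $A(0)$ has the kernel $-2 \log (r/L)$.

After multiplication by a function in $C_0^{\infty}$, the Fourier transforms of $\log r$ and $r^2 \log r$ are $O(|\xi|^{-2})$ and $O(|\xi|^{-4})$ at infinity. Hence $A(\mu)$ and $J(\mu)$ are entire families of bounded operators, and $Q(\lambda) - A(0)$ is compact.

\begin{lem} \label{COERCIVE}
There is $C > 0$ such that $\la A(0) f, \bar{f} \ra \geq C^{-1} \|f\|_{H^{-1}}^2$ for $f \in X$. Consequently, $A(\mu)$ is invertible in some disc $|\mu| \leq \mu_0$.
\end{lem}

\begin{proof}
Let $\nu$ be the uniform probability measure on $\{|x| = L/2\}$. Its potential for the kernel $-2 \log (r/L)$ equals $2 \log 2$ on $\{|x| \leq L/2\}$. Write $f = m \nu + f_0$ with $m = \la f, 1 \ra$. Then $f_0$ has mass zero, the cross terms vanish, and
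$$\la A(0) f, \bar{f} \ra = (2 \log 2) |m|^2 + \frac{1}{\pi} \int_{\R^2} |\hat{f}_0(\xi)|^2 |\xi|^{-2} d\xi.$$
This proves the inequality. Invertibility follows from the Lax--Milgram lemma and continuity in $\mu$.
\end{proof}

\begin{prop} \label{POLES}
A point $\lambda_0 \in \Lambda$ is a resonance if and only if $Q(\lambda_0)$ is not invertible.
\end{prop}

\begin{proof}
The family $Q(\lambda)$ is holomorphic and Fredholm of index zero. It is coercive when $\arg \lambda = \pi/2$. So $Q(\lambda)^{-1}$ is meromorphic on $\Lambda$.

For $0 < \arg \lambda < \pi$, away from the poles of $Q^{-1}$, and for $g \in L^2(\Omega)$, we have
\begin{equation} \label{KREIN}
R_{\Omega}(\lambda) g = R_0(\lambda) g - 4 \pi R_0(\lambda) Q(\lambda)^{-1} [R_0(\lambda) g].
\end{equation}
Indeed, the right side is a function $u \in H^1(\R^2)$ with $[u] = 0$, and it solves $(-\Delta - \lambda^2) u = g$ in $\Omega$. This formula provides the continuation of $R_{\Omega}$, and shows that there is no pole where $Q$ is invertible.

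Suppose that $Q(\lambda_0)$ is not invertible, and let $f_1, \dots, f_N$ be a basis of its kernel. The leading Laurent coefficient of $Q^{-1}$ at $\lambda_0$ is symmetric and has range in the kernel. It is thus of the form $\sum a_{ij} f_i \otimes f_j \neq 0$. The corresponding coefficient of (\ref{KREIN}) is $-4 \pi \sum a_{ij} u_i \otimes u_j$, where $u_i = R_0(\lambda_0) f_i |_{\Omega}$. It remains to check that the $u_i$ are linearly independent.

Let $Q(\lambda_0) f = 0$, and suppose that $u = R_0(\lambda_0) f$ vanishes in $\Omega$. Since $[u] = 0$, it also vanishes almost everywhere on $K$. Hence $u = 0$, and $f = (-\Delta - \lambda_0^2) u = 0$.
\end{proof}

\subsection{Expansion of the determinant}

For $m \geq 0$ we put
\begin{equation} \label{MODES}
u_m(z) = z^m \sum_{k = 0}^{\infty} \frac{m! \, (\mu |z|^2)^k}{k! \, (m + k)!},
\end{equation}
and we define $u_{-m}$ by the same formula with $\bar{z}^m$ in place of $z^m$. By the addition theorem for Bessel functions \cite{W}, the kernel of $J(\mu)$ equals
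$$\sum_{m \in \Z} \epsilon_m \mu^{|m|} u_m(x) u_{-m}(y), \qquad \epsilon_m = \frac{(-1)^m}{(|m|!)^2}.$$
We have $\|[u_m]\|_{X'} \leq C^{|m| + 1}$ for $|\mu| \leq \mu_0$, so $A(\mu)^{-1} J(\mu)$ is of trace class on $X$. We now treat $\mu$ and $w$ as independent variables and set
$$D(\mu, w) = \det \big( I + w A(\mu)^{-1} J(\mu) \big).$$
By Proposition \ref{POLES}, the resonances with $|\mu| < \mu_0$ are the zeros of $D$ on the curve $\mu = \kappa e^{-w}$.

Let $T(\mu)$ be the matrix with entries $T_{ml}(\mu) = \la A(\mu)^{-1} [u_l], u_{-m} \ra$. For a finite set $M \subset \Z$, let $T_M$ be its principal submatrix with indices in $M$. The expansion of a Fredholm determinant in principal minors gives
\begin{equation} \label{MINORS}
D(\mu, w) = \sum_{M} w^{\# M} \Big( \prod_{m \in M} \epsilon_m \mu^{|m|} \Big) \det T_M(\mu).
\end{equation}
Since $\det T_M$ is the pairing of two exterior products of vectors in Hilbert space, it satisfies
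\begin{equation} \label{GRAM}
|\det T_M(\mu)| \leq \prod_{m \in M} C^{|m| + 1},
\end{equation}
with a new constant $C$. We abbreviate $M_n = \{ m : |m| \leq n \}$.

\section{\label{SMALL} Asymptotics of the small resonances}

We prove Theorem \ref{FORMULA} in two steps. First we calculate the matrix $T(0)$, and then we pass to a scaling limit in (\ref{MINORS}).

\subsection{The matrix $T(0)$}

Let $\HH_n$ be the space of complex valued harmonic polynomials of degree at most $n$. By Lemma \ref{COERCIVE},
$$\E(h, k) = \la A(0)^{-1} [h], \bar{k} \ra$$
is a Hermitian inner product on $\HH_n$. It is definite because $[h] = 0$ forces $h$ to vanish in the interior of $K$. The matrix $T_{M_n}(0)$ is the Gram matrix of the monomials $1, z^j, \bar{z}^j$.

The inner product is simplest in the basis of Faber polynomials. For regular boundaries the following is a form of the calculation in \cite{CKL}. We give a proof that covers all obstacles.

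\begin{lem} \label{STATIC}
For $j, l \geq 1$ we have
$$\E(F_j, 1) = 0, \qquad \E(F_j, F_l) = j \delta_{jl}, \qquad \E(F_j, \bar{F}_l) = j l \, g_{jl}.$$
\end{lem}

\begin{proof}
Define $V_j$ by $V_j(\psi(\zeta)) = \zeta^j - \bar{\zeta}^{-j}$ in $\Omega$, and by $V_j = 0$ on $K$. It is continuous, since $|\zeta| \to 1$ at $\partial \Omega$. By conformal invariance it has a finite Dirichlet integral over bounded subsets of $\Omega$. Hence $V_j \in H^1_{loc}$ and $[V_j] = 0$.

The function $U_j = F_j - V_j$ is harmonic in $\Omega$, where
\begin{equation} \label{UJ}
U_j(\psi(\zeta)) = \bar{\zeta}^{-j} + j \sum_{l \geq 1} g_{jl} \zeta^{-l}.
\end{equation}
So $U_j = O(|x|^{-1})$, and
$$f_j := - \frac{1}{4 \pi} \Delta U_j = \frac{1}{4 \pi} \Delta V_j$$
is an element of $X$ of mass zero. By Liouville's theorem, $U_j$ is the potential of $f_j$ for the kernel $-2 \log (r/L)$. Therefore $A(0) f_j = [U_j] = [F_j]$.

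Let $h$ be a harmonic polynomial, and write $h \circ \psi = \alpha_0 + \sum_{m \neq 0} (\alpha_m \zeta^m + \alpha'_m \bar{\zeta}^m)$. We apply Green's formula inside a level curve of $|\psi^{-1}|$, and evaluate the boundary integral in the coordinate $\zeta = \rho e^{i \theta}$. There $V_j = (\rho^j - \rho^{-j}) e^{i j \theta}$, and the coefficient of $e^{-ij\theta}$ in $h$ is $\alpha'_j \rho^j + \alpha_{-j} \rho^{-j}$. Thus
$$\la f_j, h \ra = \frac{1}{4 \pi} \int_0^{2 \pi} (h \, \partial_{\rho} V_j - V_j \, \partial_{\rho} h) \, \rho \, d\theta = j (\alpha'_j + \alpha_{-j}).$$
The Lemma follows from (\ref{FABER}) on taking $h = 1$, $\bar{F}_l$ and $F_l$.
\end{proof}

For $n \geq 1$, let $S_n$ be the Schur complement of $T_{M_{n-1}}(0)$ in $T_{M_n}(0)$. It is the $2 \times 2$ Gram matrix of $z^n, \bar{z}^n$ in the quotient $\HH_n / \HH_{n-1}$.

\begin{cor} \label{EIGEN}
The eigenvalues of $S_n$ are $s_n^{\pm} = n c^{2n} (p_n \pm |q_n|)$.
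\end{cor}

\begin{proof}
The form $\E$ is the complexification of a real inner product. So the eigenvalues of $S_n$ are the extreme values of the squared norm in $\HH_n / \HH_{n-1}$ of $\sqrt{2} \re (a_n z^n)$, for $|a_n| = 1$. This norm may be computed by minimizing over real polynomials.

By Lemma \ref{STATIC}, the polynomial $h = \sqrt{2} \re P_a$ is orthogonal to the constants, and $\E(h, h) = E_n(a)$. Also $h \equiv n^{-1/2} c^{-n} \sqrt{2} \re (a_n z^n)$ modulo $\HH_{n-1}$. By Proposition \ref{PQPROP}(i), the squared norm in question is
\begin{equation} \label{QNORM}
n c^{2n} \big( p_n + \re (q_n a_n^2) \big).
\end{equation}
Its extreme values are $s_n^{\pm}$.
\end{proof}

\subsection{The scaling limit}

We fix $n \geq 1$ and put
$$D_n(\mu, \xi) = \mu^{n^2} D(\mu, \xi \mu^{-n}).$$
In the resulting series (\ref{MINORS}), the term of $M$ contains $\mu$ to the explicit power
\begin{equation} \label{POWER}
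n^2 + \sum_{m \in M} (|m| - n) = \sum_{m \notin M, \; |m| < n} (n - |m|) \; + \sum_{m \in M, \; |m| > n} (|m| - n).
\end{equation}
This is non-negative, and it vanishes exactly when $M_{n-1} \subset M \subset M_n$. By (\ref{GRAM}) the series converges locally uniformly, so $D_n$ is holomorphic in $\{|\mu| < \mu_0\} \times \C$.

We write the coefficient of $w^{2n+1}$ in $D$ as $\mu^{n(n+1)} e_n(\mu)$. Then $e_n$ is holomorphic, and
$$e_n(0) = \Big( \prod_{|m| \leq n} \epsilon_m \Big) \det T_{M_n}(0) \neq 0.$$
Summing over the four sets $M$ for which (\ref{POWER}) vanishes, we obtain
\begin{equation} \label{DZERO}
D_n(0, \xi) = e_{n-1}(0) \, \xi^{2n-1} (1 + \epsilon_n s_n^+ \xi)(1 + \epsilon_n s_n^- \xi).
\end{equation}
For small $\mu$, therefore, $D_n(\mu, \cdot)$ has two zeros, counted with multiplicity, which tend to the non-zero roots of (\ref{DZERO}). They are the roots of a polynomial
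\begin{equation} \label{WEIER}
Z_n(\mu, \xi) = \xi^2 - \sigma_n(\mu) \xi + \pi_n(\mu)
\end{equation}
with holomorphic coefficients. By the quadratic formula they are holomorphic functions $\xi_{\pm}(t)$ of $t = \mu^{1/2}$.

\begin{lem} \label{EXIST}
Let $\xi(t)$ be either of these two functions. There is a sequence of resonances along which $t = \kappa^{1/2} e^{-w/2} \to 0$ and $\mu^n w = \xi(t)$.
\end{lem}

\begin{proof}
We choose a branch of $\log \xi(t)$ near $t = 0$. It suffices to solve, for large positive integers $j$, the equation
\begin{equation} \label{FIXED}
w = \frac{1}{n} \Big( \log w + n \log \kappa - \log \xi(\kappa^{1/2} e^{-w/2}) + 2 \pi i j \Big).
\end{equation}
Put
$$w_j = \frac{1}{n} \Big( \log \frac{2 \pi i j}{n} + n \log \kappa - \log \xi(0) + 2 \pi i j \Big).$$
On the disc $|w - w_j| \leq 1$ we have $\re w \to + \infty$ and $n w / (2 \pi i j) \to 1$ as $j \to \infty$. So the right side of (\ref{FIXED}) equals $w_j + o(1)$ there. By Rouch\'e's theorem, (\ref{FIXED}) has a solution in the disc.
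\end{proof}

\subsection{Proof of Theorem \ref{FORMULA}}

Suppose that $\mu \to 0$ and $\mu^n w \to \xi_0 \neq 0$ along a sequence of resonances. Then $D_n(0, \xi_0) = 0$, so $\xi_0 = -1/(\epsilon_n s_n^{\pm})$. By Lemma \ref{EXIST}, both values occur. According to (\ref{MUW}),
$$\mu^n w = (-1)^{n+1} 2^{1 - 2n} \lambda^{2n} \log \lambda + O(|\lambda|^{2n}).$$
Together with Corollary \ref{EIGEN}, this gives (\ref{LIMITS}).

It follows that $\Res(K)$ determines the set $\{s_n^+, s_n^-\}$, and hence its largest element $s_n^+$ and its smallest element $s_n^-$. By Proposition \ref{PQPROP}(iii), $c = \lim_{n} (s_n^+)^{1/2n}$. Then $p_n$ and $|q_n|$ are read off from $s_n^{\pm}$. \qed

\section{\label{INVERSE} Rigidity and regularity}

\subsection{Proof of Theorem \ref{RIGID}}

Theorem \ref{FORMULA} and Proposition \ref{TOP} have the following immediate consequence.

\begin{lem} \label{CIRCLE}
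Let $K, \tilde{K}$ be isopolar and let $k \geq 1$. Then $c = \tilde{c}$. If $b_j = \tilde{b}_j$ for $1 \leq j < k$, then
$$|\tilde{b}_k - z_k| = |b_k - z_k|, \qquad z_k = z_k(b_1, \dots, b_{k-1}).$$
\end{lem}

Consider all obstacles which are isopolar to $K_0$ and symmetric in the real axis. Let $\Sigma_k \subset \R^k$ be the set of their coefficient vectors $(b_1, \dots, b_k)$. A circle meets the real line in at most two points. So by Lemma \ref{CIRCLE} and induction on $k$,
$$\# \Sigma_k \leq 2^k.$$

Each $K_t$ can be brought by a rigid motion to a position where it is symmetric in the real axis. Therefore $(b_1(t), \dots, b_k(t))$ lies in the union of the orbits of the points of $\Sigma_k$ under the rotations (\ref{ROT}). This is a finite union of compact sets, any two of which are equal or disjoint. Since the $b_j(t)$ are continuous in $t$, the vector stays in a single orbit.

Now fix $t$. For each $k$, the set of $\phi \in \R / 2 \pi \Z$ such that
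$$b_j(t) = e^{i(j+1) \phi} b_j(0), \qquad 1 \leq j \leq k,$$
is compact and non-empty. These sets decrease with $k$, so they have a common point. As the capacity is constant, $K_t$ is a translate of a rotation of $K_0$. \qed

\subsection{Proof of Theorem \ref{REG}}

Suppose that $\partial K$ is a $C^{\infty}$ (resp. analytic) Jordan curve. By Lemma \ref{DECAY}, the matrices $B$ in (\ref{PQ}) have norm at most $(1 - \|G\|^2)^{-1}$. Moreover, $|v|$ and $|G_{nn}|$ decrease rapidly (resp. exponentially) in $n$. So the same is true of $1 - p_n$ and $|q_n|$.

By Theorem \ref{FORMULA}, these two sequences are shared by $\tilde{K}$. Proposition \ref{PQPROP}(ii), applied to $\tilde{K}$, gives
$$|\tilde{G}_{jn}| \leq (1 - p_n)^{1/2} \quad (j < n), \qquad |\tilde{G}_{nn}| \leq |q_n| + 1 - p_n.$$
Since $\tilde{G}$ is symmetric, $\tilde{g}_{jl}$ decreases rapidly (resp. exponentially) in $j + l$. The Theorem now follows from Lemma \ref{DECAY}. \qed

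\subsection{Proof of Theorem \ref{BUMP}}

Odd extension identifies $H^1_0(\Omega^+)$ with the part of $H^1_0(\Omega)$ which is odd under $z \mapsto \bar{z}$. So the resolvent of $\Omega^+$ is the odd part of $R_{\Omega}$. All of the operators in \S \ref{LAYER} commute with the reflection. The proof of Proposition \ref{POLES} then shows that the resonances of $\Omega^+$ are the points where the odd part of $Q(\lambda)$ is not invertible.

The odd part of $J(\mu)$ has the kernel
$$\sum_{m \geq 1} \epsilon_m \mu^m u^{o}_m(x) u^{o}_m(y), \qquad u_m^{o} = \frac{u_m - u_{-m}}{i \sqrt{2}}.$$
Hence the determinant $D^{o}$ on the odd subspace has an expansion (\ref{MINORS}) in which $M$ runs over finite sets of positive integers. As in (\ref{POWER}), the function $\mu^{n(n-1)/2} D^{o}(\mu, \xi \mu^{-n})$ is holomorphic at $\mu = 0$. Only $M = \{1, \dots, n-1\}$ and $M = \{1, \dots, n\}$ contribute to its value there, which is a non-zero multiple of
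$$\xi^{n-1} (1 + \epsilon_n s_n^{o} \xi).$$
Here $s_n^{o}$ is the squared distance from $\sqrt{2} \im z^n$ to the odd part of $\HH_{n-1}$. Even and odd polynomials are orthogonal, so it is also the squared distance to $\HH_{n-1}$. Since $q_n$ is real, (\ref{QNORM}) with $a_n = -i$ gives
$$s_n^{o} = n c^{2n} (p_n - q_n).$$

The proof of Lemma \ref{EXIST} applies to the root $-1/(\epsilon_n s_n^{o})$. Thus this root is the only finite non-zero limit point of $\mu^n w$ along small resonances of $\Omega^+$, and the resonances determine $s_n^{o}$. By Proposition \ref{PQPROP}(iii) they determine $c$, and hence $p_n - q_n$.

The two symmetries force $b_k = 0$ for all even $k \geq 0$. By Proposition \ref{TOP}, $p_n - q_n$ equals $- n b_{2n-1}$ plus a function of $b_1, \dots, b_{2n-2}$. So the odd coefficients are determined one after the other, and $\psi = \tilde{\psi}$. \qed

\section{\label{SECOND} The first correction for large $n$}

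This section is devoted to the proof of the following:

\begin{prop} \label{MOMENTS}
If $K, \tilde{K}$ are isopolar and are bounded by $C^{\infty}$ Jordan curves, then
$$\sum_{k \geq 1} k^{2m+1} |b_k|^2 = \sum_{k \geq 1} k^{2m+1} |\tilde{b}_k|^2, \qquad m = 0, 1, 2, \dots.$$
\end{prop}

The two obstacles have the same capacity. After a common dilation and separate translations, we may assume that $c = 1$ and $b_0 = 0$ for both. We will study the numbers
$$\tau_n = \frac{e_n'(0)}{e_n(0)} - \frac{e_{n-1}'(0)}{e_{n-1}(0)}, \qquad n \geq 2.$$
We first show that they are resonance invariants. Then we calculate them modulo $O(n^{-\infty})$.

\subsection{Invariance}

\begin{lem} \label{TAUINV}
If $K, \tilde{K}$ are isopolar, then $\tau_n = \tilde{\tau}_n$.
\end{lem}

\begin{proof}
Let $\xi(t)$ be a root of $Z_n(t^2, \cdot)$. By Lemma \ref{EXIST}, the holomorphic function $\tilde{D}_n(t^2, \xi(t))$ has zeros accumulating at $t = 0$, so it vanishes identically. As $\xi(0) \neq 0$, it follows that $\xi(t)$ is a root of $\tilde{Z}_n(t^2, \cdot)$. The same holds with the obstacles interchanged. Two monic quadratics with the same set of roots are equal, so $Z_n = \tilde{Z}_n$.

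Next we factor $D_n = Z_n H$, where $H$ is holomorphic and $H(0, \xi) = e_n(0) \xi^{2n-1}$. In particular $e_{n-1}(0) = \pi_n(0) e_n(0)$. By (\ref{POWER}), $\partial_{\mu} D_n(0, \xi)$ contains only the powers $\xi^{2n-2}, \dots, \xi^{2n+2}$. Hence
$$\partial_{\mu} H(0, \xi) = e_n(0) \big( h_- \xi^{2n-2} + h_0 \xi^{2n-1} + h_+ \xi^{2n} \big)$$
for some constants $h_-, h_0, h_+$.

The highest power in $\partial_{\mu} D_n(0, \xi)$ comes from the sets $M$ obtained by adding one of $\pm (n+1)$ to $M_n$. The lowest comes from deleting one of $\pm (n-1)$ from $M_{n-1}$. The corresponding ratios of minors are the diagonal entries of $S_{n+1}$ and of $S_{n-1}^{-1}$. Thus
$$h_+ = \epsilon_{n+1} \tr S_{n+1}, \qquad h_- = \epsilon_{n-1}^{-1} \tr S_{n-1}^{-1}.$$
The coefficients of $\xi^{2n+1}$ and $\xi^{2n-1}$ in $D_n$ are $e_n$ and $e_{n-1}$. Comparing them with those of $Z_n H$, we find at $\mu = 0$ that
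$$\frac{e_n'}{e_n} = h_0 - \sigma_n h_+, \qquad \frac{e_{n-1}'}{e_{n-1}} = h_0 + \frac{\pi_n' - \sigma_n h_-}{\pi_n}.$$
The unknown $h_0$ cancels in the difference. The remaining terms are determined by $Z_n$ and by the eigenvalues of $S_{n \pm 1}$.
\end{proof}

\subsection{The derivative of the inner product}

Let $\dot{\E}$ be the Hermitian form on harmonic polynomials whose matrix in the monomial basis is $T'(0)$.

\begin{lem} \label{VARIATION}
Let $h = P' + \overline{R'}$, where $P, R$ are polynomials in $z$, and suppose that $h$ is orthogonal to $\HH_1$. Put $f = A(0)^{-1} [h]$, and let $U$ be the potential of $f$ for the kernel $-2 \log (r/L)$. Then $U = O(|x|^{-2})$, and
\begin{equation} \label{EDOT}
\dot{\E}(h, h) = \frac{1}{\pi} \int_{\R^2} |U|^2 dx + 2 \re \la \bar{f}, \bar{z} P + z \bar{R} \ra.
\end{equation}
\end{lem}

\begin{proof}
The hypothesis says that $f$ annihilates $1, z, \bar{z}$, which gives the decay of $U$. By (\ref{MODES}), $\partial_{\mu} u_m = \bar{z} z^{m+1}/(m+1)$ at $\mu = 0$ for $m \geq 0$, and $\partial_{\mu} u_{-m}$ is its conjugate. Differentiating the definition of $T(\mu)$, we get
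$$\dot{\E}(h, h) = - \la A'(0) f, \bar{f} \ra + 2 \re \la \bar{f}, \bar{z} P + z \bar{R} \ra.$$
The constant terms of $P$ and $R$ do not affect the last pairing.

By (\ref{HANKEL}), the kernel of $A'(0)$ is $-2 r^2 \log r$ plus a multiple of $r^2$. The kernel $r^2$ contributes nothing, because $f$ annihilates affine functions. The function $W = (-2 r^2 \log r) * f$ satisfies $\Delta W = 4 U$. At infinity, $W = O(\log |x|)$ and $\nabla W = O(|x|^{-1})$. Since $\bar{f} = - \Delta \bar{U} / 4 \pi$, integration by parts gives $\la \bar{f}, W \ra = - \pi^{-1} \int |U|^2 dx$.
\end{proof}

\subsection{Asymptotics of $\tau_n$}

\begin{lem} \label{TAUASY}
Suppose that $\partial K$ is a $C^{\infty}$ Jordan curve, with $c = 1$ and $b_0 = 0$. Then
$$\tau_n = \frac{4 n}{n^2 - 1} + \frac{8}{n (n^2 - 1)} - 4 n \sum_{k \geq 1, \; k \neq n} \frac{k |b_k|^2}{n^2 - k^2} + O(n^{-\infty}).$$
\end{lem}

\begin{proof}
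From (\ref{MINORS}) we have
\begin{equation} \label{LOGDER}
\frac{e_n'(0)}{e_n(0)} = \frac{d}{d \mu} \log \det T_{M_n}(\mu) \Big|_{\mu = 0} - \frac{1}{(n+1)^2} \sum_M \frac{\det T_M(0)}{\det T_{M_n}(0)}.
\end{equation}
The sum runs over the four sets obtained from $M_n$ by replacing one of $\pm n$ with one of $\pm (n+1)$. We treat the two terms separately.

By Lemmas \ref{STATIC} and \ref{DECAY}, the Gram matrix of the polynomials $F_j / \sqrt{j}$, $\bar{F}_j / \sqrt{j}$ is bounded below by $1 - \|G\| > 0$. It differs from the identity by a matrix with rapidly decreasing entries.

\medskip

\noindent {\bf (i)} {\it The second term.} Since $b_0 = 0$, we have $z^n \equiv F_n$ and $z^{n+1} \equiv F_{n+1}$ modulo $\HH_{n-1}$. So the Gram matrix of $z^n, \bar{z}^n, z^{n+1}, \bar{z}^{n+1}$ in $\HH_{n+1} / \HH_{n-1}$ equals
$$\operatorname{diag}(n, n, n+1, n+1) + O(n^{-\infty}).$$
Each ratio in (\ref{LOGDER}) is thus $(n+1)/n + O(n^{-\infty})$. Up to such an error, the contribution of the second term to $\tau_n$ is
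$$- \frac{4}{n(n+1)} + \frac{4}{n(n-1)} = \frac{8}{n(n^2 - 1)}.$$

\noindent {\bf (ii)} {\it Reduction of the first term.} The first term of (\ref{LOGDER}) is the trace of $\dot{\E}$ on $\HH_n$ with respect to $\E$. Its contribution to $\tau_n$ is therefore $\dot{\E}(h_1, h_1) + \dot{\E}(h_2, h_2)$, where $h_1, h_2$ is any orthonormal basis of $\HH_n \ominus \HH_{n-1}$. We may choose the basis so that $h_1 - F_n / \sqrt{n}$ and $h_2 - \bar{F}_n / \sqrt{n}$ are combinations of $F_j, \bar{F}_j$, $1 \leq j \leq n$, with coefficients $O(n^{-\infty})$.

We check that these corrections change (\ref{EDOT}) by $O(n^{-\infty})$. By (\ref{FABER}) and the maximum principle, the $F_j$ are uniformly bounded on $K$. So are suitable primitives of them. Since the boundary is smooth, the density $f_j$ in the proof of Lemma \ref{STATIC} is the measure
\begin{equation} \label{MEASURE}
\la f_j, \varphi \ra = \frac{j}{2 \pi} \int_0^{2 \pi} \varphi(\psi(e^{i \theta})) e^{i j \theta} d \theta,
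\end{equation}
whose total variation is $j$. This takes care of the pairing in (\ref{EDOT}) and of the integral over $K$, where $U = h_1$ or $h_2$.

For the integral over $\Omega$, let $U$ be the potential attached to $h_1$. By (\ref{UJ}), $U \circ \psi - n^{-1/2} \bar{\zeta}^{-n}$ is a series in $\zeta^{-l}, \bar{\zeta}^{-l}$ whose coefficients have $\ell^1$ norm $O(n^{-\infty})$. The terms with $l = 1$ are absent, since $U = O(|x|^{-2})$. So the series is bounded by $O(n^{-\infty}) |\zeta|^{-2}$, and is negligible in $L^2$. The same applies to $h_2$, after complex conjugation.

Let $P$ be a primitive of $F_n$ which is bounded on $K$ uniformly in $n$. We have shown that, modulo $O(n^{-\infty})$, both $\dot{\E}(h_1, h_1)$ and $\dot{\E}(h_2, h_2)$ equal $n^{-1} (I_1 + I_2 + 2 \re I_3)$, where
$$I_1 = \frac{1}{\pi} \int_K |P'|^2 dx, \qquad I_2 = \frac{1}{\pi} \int_{|\zeta| > 1} |\zeta|^{-2n} |\psi'(\zeta)|^2 \, dA(\zeta), \qquad I_3 = \la \bar{f}_n, \bar{z} P \ra.$$

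\noindent {\bf (iii)} {\it The three integrals.} Put $b_{-1} = 1$, so that $\psi'(\zeta) = - \sum_{k \geq -1} k b_k \zeta^{-k-1}$. Until the end of the proof, sums run over $k \geq -1$, $k \neq n$, and equalities hold modulo $O(n^{-\infty})$.

On the unit circle, $(P \circ \psi)' = (F_n \circ \psi) \psi' = \zeta^n \psi'$. So we may choose the primitive such that
$$P(\psi(\zeta)) = \sum_k \frac{k b_k}{k - n} \zeta^{n - k} \qquad \mbox{in } C^1(\{|\zeta| = 1\}).$$
It is uniformly bounded, as required. We use (\ref{AREA}) for $I_1$, polar coordinates for $I_2$, and (\ref{MEASURE}) for $I_3$. The result is
$$I_1 = \sum_k \frac{k^2 |b_k|^2}{n - k}, \qquad I_2 = \sum_k \frac{k^2 |b_k|^2}{n + k}, \qquad I_3 = - n \sum_k \frac{k |b_k|^2}{n - k}.$$
Consequently
$$\frac{2}{n} (I_1 + I_2 + 2 \re I_3) = - 4 n \sum_k \frac{k |b_k|^2}{n^2 - k^2}.$$
The term $k = -1$ equals $4n/(n^2 - 1)$. Adding the contribution from (i) completes the proof.
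\end{proof}

\subsection{Proof of Proposition \ref{MOMENTS}}

Since $b_k$ is rapidly decreasing, the terms with $k > n/2$ in Lemma \ref{TAUASY} add up to $O(n^{-\infty})$. Expanding the others in geometric series, we get
$$\sum_{k \geq 1, \; k \neq n} \frac{k |b_k|^2}{n^2 - k^2} \; \sim \; \sum_{m = 0}^{\infty} n^{-2m-2} \sum_{k \geq 1} k^{2m+1} |b_k|^2, \qquad n \to \infty.$$
By Lemmas \ref{TAUINV} and \ref{TAUASY}, this asymptotic expansion is the same for $K$ and $\tilde{K}$. \qed

\section{Completion of the proof of Theorem \ref{ANALYTIC}}

\noindent {\bf (i)} By Theorem \ref{REG}, $\partial \tilde{K}$ is also an analytic Jordan curve. So $b_k$ and $\tilde{b}_k$ both decrease exponentially, and
$$\sum_{k \geq 1} k \big( |b_k|^2 - |\tilde{b}_k|^2 \big) \cos k \theta$$
is a real analytic function of $\theta \in \R$. By Proposition \ref{MOMENTS}, its Taylor series at $0$ vanishes. Hence the function is zero, and $|b_k| = |\tilde{b}_k|$ for all $k \geq 1$.

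By (\ref{ROT}), an obstacle is invariant under a rotation of order $N$ if and only if $b_k = 0$ whenever $k \geq 1$ and $N$ does not divide $k + 1$. This condition involves only the moduli $|b_k|$.

\medskip

\noindent {\bf (ii)} We expand the matrix $B$ in (\ref{PQ}) as a Neumann series:
$$q_n = G_{nn} + \sum_{r = 0}^{\infty} v^T (\bar{\Gamma} \Gamma)^r \bar{\Gamma} v.$$
By (\ref{GPOLY}), this expresses $q_n$ as a series of monomials in the $b_k$ and $\bar{b}_k$ with non-negative coefficients. For $K$, all of the terms are non-negative and their sum is $q_n$. By (i), the corresponding terms for $\tilde{K}$ have the same absolute values. But $|\tilde{q}_n| = q_n$ by Theorem \ref{FORMULA}. So equality holds in the triangle inequality, and all non-zero terms of the series for $\tilde{q}_n$ have the same argument.

Every product $b_{k_1} \cdots b_{k_r}$ with $\sum_i (k_i + 1) = 2n$ occurs in $g_{nn}$ with a positive coefficient. Indeed, as we split $k_i + 1 = j_i + l_i$ with $j_i, l_i \geq 1$, the sum $\sum_i j_i$ takes all values from $r$ to $2n - r$. One of these values is $n$, since $r \leq n$.

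Let ${\mathcal S} = \{ k + 1 : k \geq 1, \; b_k > 0 \}$. For $s \in {\mathcal S}$ write $\tilde{b}_{s-1} = \chi_s b_{s-1}$, so that $|\chi_s| = 1$. We have just shown that
\begin{equation} \label{CHAR}
s_1 + \cdots + s_r = s_1' + \cdots + s'_{r'} \quad \Longrightarrow \quad \chi_{s_1} \cdots \chi_{s_r} = \chi_{s_1'} \cdots \chi_{s'_{r'}}
\end{equation}
for elements of ${\mathcal S}$, provided that the common sum is even. If the sum is odd, then ${\mathcal S}$ contains an odd element, which we may add to both sides. So (\ref{CHAR}) holds in all cases.

It follows that $s \mapsto \chi_s$ extends to a character of the subgroup of $\Z$ generated by ${\mathcal S}$. Hence there is an angle $\phi$ such that $\chi_s = e^{i s \phi}$ for all $s \in {\mathcal S}$. Thus $\tilde{b}_k = e^{i(k+1) \phi} b_k$ for all $k \geq 1$. Since also $\tilde{c} = c$, the obstacle $\tilde{K}$ is a translate of a rotation of $K$. \qed

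\end{document}
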